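# The Arveson–Douglas conjecture via a Toeplitz operator with a matrix weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Arveson–Douglas conjecture for all graded submodules of finite multiplicity, with the conjectured Schatten exponents, on the Drury–Arveson, Hardy and Bergman spaces of the ball. On weighted Bergman spaces we prove it for all polynomial submodules, graded or not. No smoothness, reducedness or transversality is assumed.

## 1. The problem and the result

Let $\mathbb B\subset\mathbb C^n$ be the unit ball, $\rho=1-|z|^2$, and $\mathcal P=\mathbb C[z_1,\dots,z_n]$. For $\alpha>-1$, let $A^2_\alpha$ be the Bergman space with norm $\|f\|_\alpha^2=\int_{\mathbb B}|f|^2\rho^\alpha\,dV$.

Call a Hilbert space $H$ *regular* if it is the completion of $\mathcal P$ in a norm
$$\|f\|_H^2=\sum_k b_k\|f_k\|_0^2,\qquad b_k>0,\quad b_k/b_{k-1}=1+O(1/k),$$
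where the $f_k$ are the homogeneous parts of $f$. The Drury–Arveson, Hardy and Dirichlet spaces and all $A^2_\alpha$ are regular.

Let $0\ne M\subsetneq\mathcal P^r$ be a submodule, and let $d$ be the Krull dimension of $\mathcal P^r/M$. For an ideal, $d$ is the dimension of its zero set. Call $M$ *graded* if it is spanned by homogeneous elements for some assignment of positive integer degrees to the variables and nonnegative integer degrees to the standard basis vectors. This includes the homogeneous and quasi-homogeneous cases.

Let $P$ be the orthogonal projection of $H^r$ onto the closure $[M]$, and put $Q=1-P$. Let $Z_j$ be multiplication by $z_j$, with compressions $Z_j^P$ and $Z_j^Q$ to $[M]$ and $[M]^\perp$. Put $N=\sum z_j\partial_j$.

**Arveson's conjecture** [1] states that, for homogeneous $M$ in the Drury–Arveson space, the commutators $[(Z_i^P)^*,Z_j^P]$ and $[(Z_i^Q)^*,Z_j^Q]$ lie in the Schatten class $\mathcal S^p$ for $p>n$. **Douglas's refinement** [2] asks for $p>d$ on the quotient. The same questions have been studied for nonhomogeneous ideals in the Bergman space.

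Write $\mathcal S^{p,\infty}$ for the operators whose $\nu$-th singular value is $O(\nu^{-1/p})$. This class is contained in $\mathcal S^{p'}$ for every $p'>p$.

**Theorem 1.** *Suppose that either*

* *(a) $M$ is graded and $H$ is any regular space, or*
* *(b) $M$ is arbitrary and $H=A^2_\alpha$ with $\alpha>-1$.*

*Then there are bounded operators $B_j$ such that*
$$QZ_j^*P=Q(N+1)^{-1/2}B_j. \tag{1}$$
*If $d\ge1$, then*
$$[P,Z_j]\in\mathcal S^{2d,\infty},\qquad [(Z_i^Q)^*,Z_j^Q]\in\mathcal S^{d,\infty},\qquad [(Z_i^P)^*,Z_j^P]\in\mathcal S^{n,\infty}.$$
*If $d=0$, then $Q$ has finite rank and the last inclusion still holds.*

*In case (b), $[M]$ consists of all $f\in(A^2_\alpha)^r$ whose germ at every $z\in\mathbb B$ lies in $\mathcal O_zM$.*

Part (a) proves both conjectures. Part (b), applied to radical ideals, proves the "geometric" Arveson–Douglas conjecture on the Bergman space for every algebraic variety. For $d\geq2$, the example $M=(z_{d+1},\dots,z_n)$ shows that $\mathcal S^{d,\infty}$ cannot be replaced by $\mathcal S^d$. I make no claim about nongraded modules in the Hardy or Drury–Arveson space.

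### Best previous results

The following account, like the references, is from memory.

* Arveson [1] and Douglas treated monomial submodules.
* Guo and K. Wang [3] treated principal homogeneous ideals, and homogeneous ideals with $n\le3$ or $d\le1$. Guo and Zhao obtained quasi-homogeneous analogues.
* Douglas and K. Wang [4] treated all principal polynomial ideals in the Bergman space. Fang and Xia extended this to the Hardy space, and Douglas, Guo and Y. Wang to strictly pseudoconvex domains.
* Shalit, Kennedy, and Kennedy–Shalit treated modules with stable division or suitable decompositions, including ideals of unions of subspaces.
* Engliš–Eschmeier [5], Douglas–Tang–Yu [6], and Douglas–Y. Wang treated varieties that are smooth at the sphere and transversal to it. Y. Wang and Xia [7] obtained the range $p>d$ in that setting. Y. Wang [8] unified several of these cases and added certain nonradical ideals.

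To my knowledge, even compactness of the commutators was open for general homogeneous ideals in four or more variables.

### The method

The key idea of Engliš's paper [9] is the identity $K_w=T_w^{-1}K$: a change of weight is carried out by inverting a Toeplitz operator. Two steps of our proof resemble this idea.

First, we realize $[M]$ as a vector-valued Bergman space with a degenerate matrix weight $w$. This gives $P=\varepsilon T_w^{-1}\varepsilon^*$, where $\varepsilon$ is an evaluation map. In [9], ellipticity controls $T_w^{-1}$. Here the control comes from the fact that all affine rescalings of $M$ lie in one compact family of modules.

Second, we extend $T_\rho^{-1}$ to differential forms. This moves a $\bar\partial$-problem from the given weight to a large weight, where it can be solved.

Other ingredients have classical sources. The jet norms are modelled on Hörmander's function $\widetilde P$. Uniform local division follows the Cartan–Grauert–Douady theory of privileged neighbourhoods. The compact family is a Hilbert scheme in the style of Grothendieck and Haiman–Sturmfels. The patching is "cohomology with bounds", as in the Ehrenpreis–Palamodov fundamental principle.

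## 2. Standard results used

Constants may depend on $n,r,M,\alpha,H$ and on radii that have been fixed, but never on points or functions. Write $\mathbb B_R=R\mathbb B$ and $M_{\le k}=M\cap\mathcal P^r_{\le k}$. Let
$$g_z(\xi)=\frac{|\xi|^2}{\rho(z)}+\frac{|\langle\xi,z\rangle|^2}{\rho(z)^2}$$
be the complete Kähler metric with potential $-\log\rho$. Its balls are denoted $D(a,R)$.

**(F1) Algebra** [10, 11]. A homogeneous submodule $L$ of a free module over a polynomial ring has the same Hilbert function as its initial monomial module $\operatorname{in}L$. Their Castelnuovo–Mumford regularities satisfy $\operatorname{reg}L\le\operatorname{reg}\operatorname{in}L$. If $\operatorname{reg}L\le m$, then $L_{\ge m}$ is generated by $L_m$ and has a linear minimal free resolution. Also, $\dim(\mathcal P^r_{\le k}/M_{\le k})=O((k+1)^d)$.

**(F2) Coherent sheaves.** The ring $\mathcal O_z$ of holomorphic germs is flat over $\mathcal P$. On a ball, a holomorphic vector function that is locally in the image of a holomorphic matrix is globally in its image (Cartan's Theorem B).

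**(F3) $L^2$ estimates** [12, Ch. VIII]. Let $E$ be a Hermitian holomorphic bundle on a complete Kähler $n$-manifold. Suppose its Bochner–Kodaira curvature operator $[i\Theta(E),\Lambda]$ is at least $1$ on $(n,k)$-forms, where $k\ge1$. Then every $\bar\partial$-closed $L^2$ form $\omega$ of that type equals $\bar\partial u$ for some $u$ with $\|u\|\le\|\omega\|$.

**(F4) The ball** [13, Ch. 2]. For $b>-1$, the kernel $c_b\rho(\zeta)^b(1-\langle z,\zeta\rangle)^{-n-1-b}$ reproduces holomorphic functions in $L^1(\rho^b dV)$. For $\alpha>-1$, the Forelli–Rudin operator
$$\psi\longmapsto\rho(z)^{1/2}\int_{\mathbb B}\frac{\rho(\zeta)^\alpha\psi(\zeta)}{|1-\langle z,\zeta\rangle|^{n+\alpha+3/2}}\,dV(\zeta)$$
is bounded on $L^2(\rho^\alpha dV)$. Finally, for holomorphic $f$, the submean inequality and Fubini's theorem give $\|f^\#\|_\alpha\le C\|f\|_\alpha$, where $f^\#(z)=\sup_{D(z,2)}|f|$.

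## 3. Uniform local division

### A compact family of resolutions

Let $S=\mathbb C[z_0,\dots,z_n]$ with its usual grading. Identify $S_k$ with $\mathcal P_{\le k}$ by setting $z_0=1$. Then $\widetilde M=\bigoplus_kM_{\le k}$ is a homogeneous submodule of $S^r$.

Let $\mathfrak X$ be the set of homogeneous submodules $L\subset S^r$ with the same Hilbert function as $\widetilde M$. The conditions $z_iL_k\subset L_{k+1}$ are closed, so $\mathfrak X$ is a compact subset of a product of Grassmannians. Every invertible affine map $\Phi$ of $\mathbb C^n$ induces, by composition, a graded automorphism $\Phi^*$ of $S$. It preserves $\mathfrak X$.

**Lemma 2.** *There is $m\ge1$ such that $\operatorname{reg}L\le m$ for all $L\in\mathfrak X$.*

*Proof.* The monomial modules form a closed subset of $\mathfrak X$ lying in a product of finite sets. Each is isolated in this subset. Indeed, if $L'$ agrees with $L$ up to the largest degree of a generator of $L$, then $L'\supset L$, and equality of Hilbert functions forces $L'=L$. By compactness, $\mathfrak X$ contains only finitely many monomial modules. Apply (F1). ∎

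Fix this $m$, and put
$$E_{-1}=\mathbb C^r,\qquad E_0=\mathcal P_{\le m}\otimes\mathbb C^r,\qquad E_q=\mathcal P_{\le1}\otimes E_{q-1}\quad(q\ge1).$$
Multiplying the first two factors defines $S$-linear maps $\mu_q:S\otimes E_q\to S\otimes E_{q-1}$. On setting $z_0=1$, these become polynomial matrices
$$\varepsilon_q(z):E_q\to E_{q-1},$$
which evaluate the first tensor factor at $z$. We often omit the index. Letting $\Phi^*$ act on every polynomial factor, we have
$$\Phi^*\circ\varepsilon(\Phi(u))=\varepsilon(u)\circ\Phi^*. \tag{2}$$

For $L\in\mathfrak X$, define subspaces $V_q(L)\subset E_q$ by
$$V_{-1}(L)=\mathbb C^r,\qquad V_0(L)=L_m,\qquad V_{q+1}(L)=\ker\mu_q\cap\bigl(S_1\otimes V_q(L)\bigr).$$

**Lemma 3.** *The spaces $V_q(L)$ have constant dimension, depend continuously on $L$, and satisfy $V_q(\Phi^*L)=\Phi^*V_q(L)$. For every $z\in\mathbb C^n$, the complex*
$$\cdots\xrightarrow{\varepsilon}\mathcal O_z\otimes V_1(L)\xrightarrow{\varepsilon}\mathcal O_z\otimes V_0(L)\xrightarrow{\varepsilon}\mathcal O_z^r$$
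*is exact at each term with $q\ge0$. For $L=\widetilde M$, the last map has image $\mathcal O_zM$.*

*Proof.* By (F1), each successive syzygy module of $L_{\ge m}$ is generated by its linear elements. So, by induction on $q$, the complex $(S\otimes V_q(L),\mu_q)_{q\ge0}$ is the minimal free resolution of $L_{\geq m}$. Hence
$$\sum_{q\ge0}(-1)^q\dim V_q(L)\,t^{m+q}=(1-t)^{n+1}\sum_{k\ge m}\dim L_k\,t^k,$$
and the dimensions do not depend on $L$.

Kernels of constant dimension in a continuous family of linear maps vary continuously. This gives continuity, by induction on $q$. Equivariance is immediate from the definition.

Setting $z_0=1$ is exact on graded modules, because it amounts to inverting $z_0$ and taking the part of degree zero. It sends $\widetilde M_{\ge m}$ to $M$. Flatness of $\mathcal O_z$ finishes the proof. ∎

### Division with bounds

Fix positive numbers $\theta_1,\dots,\theta_n$ that are linearly independent over $\mathbb Q$. For $0<t<1$, let $\mathcal B_t$ be the Banach algebra of power series with finite norm
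$$\Big\|\sum c_\gamma u^\gamma\Big\|=\sum|c_\gamma|t^{\theta\cdot\gamma}.$$
The next lemma is classical. We include the Grauert–Hironaka proof.

**Lemma 4.** *Let $A$ be a polynomial matrix. For every sufficiently small $t$ there is $C$ with the following property. Each vector $y$ over $\mathcal B_t$ that lies in the image of $A$ over $\mathcal O_0$ equals $Ax$ for some $x$ over $\mathcal B_t$ with $\|x\|\le C\|y\|$.*

*Proof.* Give $u^\gamma e_i$ the weight $\theta\cdot\gamma+\sigma_i$, choosing the $\sigma_i$ so that all weights are distinct. On the target, use the equivalent $\ell^1$ norm in which a monomial has norm $t^{\text{weight}}$. The initial monomial of a vector is its monomial of least weight.

By Dickson's lemma there are finitely many germs $y_\nu=Ax_\nu$ whose initial monomials $\pi_\nu$ generate all initial monomials of the image. Normalize their initial coefficients to be $1$. For all small $t$, the entries of $x_\nu$ lie in $\mathcal B_t$, and $\|y_\nu-\pi_\nu\|\le\frac12\|\pi_\nu\|$.

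By sorting monomials, write $y=\sum c_\nu\pi_\nu+y'$, where no monomial of $y'$ is divisible by any $\pi_\nu$, and
$$\sum\|c_\nu\|\|\pi_\nu\|+\|y'\|=\|y\|.$$
Replacing each $\pi_\nu$ by $y_\nu$ leaves an error of norm at most $\|y\|/2$. Iterating gives $y=\sum\tilde c_\nu y_\nu+\tilde y$, where $\sum\|\tilde c_\nu\|\|\pi_\nu\|\le2\|y\|$ and no monomial of $\tilde y$ is divisible by any $\pi_\nu$. Since $\tilde y$ lies in the image, it is zero. Take $x=\sum\tilde c_\nu x_\nu$. ∎

**Proposition 5.** *Fix Hermitian norms on the $E_q$. For every $R>0$ there are $R'\in(0,R)$ and $C$ with the following property. If $L\in\mathfrak X$, $0\le q\le n$, and $G:\mathbb B_R\to V_q(L)$ is holomorphic, then some holomorphic $G':\mathbb B_{R'}\to V_q(L)$ satisfies*
$$\varepsilon G'=\varepsilon G,\qquad \sup_{\mathbb B_{R'}}|G'|\le C\sup_{\mathbb B_R}|\varepsilon G|.$$

*Proof.* By compactness, it suffices to treat one $q$ and all $L$ near a given $L^0\in\mathfrak X$. Choose orthonormal bases of $V_q(L)$ and $V_{q+1}(L)$ depending continuously on $L$, and a fixed basis of $E_{q-1}$.

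Then $\varepsilon_q$ and $\varepsilon_{q+1}$ become polynomial matrices $A_L$ and $A'_L$ of bounded degree, continuous in $L$, with $A_LA'_L=0$. Write $A,A'$ for their values at $L^0$. By Lemma 3, $\ker A=\operatorname{im}A'$ over $\mathcal O_0$.

Choose $t$ so small that Lemma 4 holds for both $A$ and $A'$, with a constant $C_0$, and that the closed polydisc with radii $t^{\theta_j}$ lies in $\mathbb B_{R/2}$. Using operator norms over $\mathcal B_t$, put
$$\eta=\|A_L-A\|+\|A'_L-A'\|.$$
This tends to zero as $L\to L^0$.

Let $y=\varepsilon G$. The equation $A_Lx=y$ has a solution over $\mathcal B_t$, namely $G$. Given any solution $x$, Lemma 4 provides $x'$ with
$$Ax'=Ax,\qquad \|x'\|\le C_0\|Ax\|\le C_0\|y\|+C_0\eta\|x\|.$$
By exactness and Lemma 4, $x-x'=A'h$ with $\|h\|\le C_0(1+C_0\|A\|)\|x\|$. Therefore
$$x-A'_Lh=x'+(A'-A'_L)h$$
is another solution. Its norm is at most $C_0\|y\|+C_1\eta\|x\|$, with $C_1$ independent of $L$.

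If $C_1\eta\le\frac12$, the infimum of the norms of all solutions is thus at most $2C_0\|y\|$. So some solution has norm at most $3C_0\|y\|$. Cauchy's estimates give $\|y\|\le C\sup_{\mathbb B_R}|y|$. Take $\mathbb B_{R'}$ inside the polydisc. ∎

From now on, $V_q=V_q(\widetilde M)$. In particular, $V_0=M_{\le m}$.

## 4. Jet norms

For $a\in\mathbb B$, let $\Gamma_a$ be the linear map equal to $\rho(a)$ on $\mathbb Ca$ and to $\rho(a)^{1/2}$ on $a^\perp$. Define the affine chart $\Phi_a(u)=a+\Gamma_au$. Direct calculation gives $g_a(\Gamma_au)=|u|^2$ and
$$\rho(\Phi_au)=\rho(a)\bigl(|1-\langle u,a\rangle|^2-|u|^2\bigr),\qquad 1-\langle\Phi_au,a\rangle=\rho(a)(1-\langle u,a\rangle). \tag{3}$$

Thus, on $|u|\le\frac14$, the metric $\Phi_a^*g$ is the pullback of $g$ under $u\mapsto u/(1-\langle u,a\rangle)$. It extends to a smooth positive definite family on the **compact** set $|a|\le1$, $|u|\le\frac14$. We record three properties of these charts.

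**(G1)** There is $\kappa\geq1$ such that $D(a,R/\kappa)\subset\Phi_a(\mathbb B_R)\subset D(a,\kappa R)$ for all $a$ and all $R\le\frac14$.

**(G2)** For every small $\eta>0$, there is a partition of unity $\{\chi_i\}$ subordinate to a locally finite family of balls $D(a_i,\eta)$ of bounded overlap, such that each derivative of $\chi_i\circ\Phi_a$ at $0$ is bounded uniformly in $i$ and $a$.

To construct it, take a maximal $\eta/(2\kappa^2)$-separated set, transplant one bump function by the charts $\Phi_{a_i}$, and normalize. The derivative bounds hold because transitions between nearby charts are uniformly bounded affine maps.

**(G3)** Let $X=\sum(z_j\partial_j+\bar z_j\bar\partial_j)$. In the chart $\Phi_a$, the field $\rho(a)X$ has uniformly bounded affine coefficients. Indeed, its $(1,0)$ part is $\sum(a_j+\rho(a)u_j)\partial_{u_j}$.

Define the *jet norm* of a polynomial $v$ at $z\in\mathbb B$ by
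$$|v|_z^2=\sum_{k\ge0}|\partial^kv(z)|_g^2,$$
where $\partial^kv$ is the tensor of ordinary holomorphic derivatives of order $k$. Give $E_q$ the tensor product norm, also written $|\cdot|_z$. On $E_{-1}$ it is the Euclidean norm.

**Lemma 6.** *The following hold uniformly for $v\in E_q$, $-1\le q\le n$.*

1. *$|v|_a=|\Phi_a^*v|_0$, and $|v|_{\Phi_a(u)}\asymp|v|_a$ for $|u|\le\frac14$.*
2. *The trivial bundle $\mathbb B\times V_q$, with the jet metric, has curvature bounded with respect to $g$.*
3. *$|v|_z\le C|v|_{tz}$ for $0<t\le1$.*
4. *If $v\in E_0$, $z,\zeta\in\mathbb B$, and $\lambda=|1-\langle z,\zeta\rangle|/\rho(\zeta)$, then*
$$|v(z)|+|1-\langle z,\zeta\rangle|\,|Nv(z)|\le C\lambda^m|v|_\zeta.$$

*Proof.* The definition of the jet norm is covariant under affine changes of coordinates. Hence $|v|^2_{\Phi_a(u)}=\mathfrak h_{a,u}(\Phi_a^*v)$, where $\mathfrak h_{a,u}$ is the jet form at $u$ for the metric $\Phi_a^*g$. These positive definite forms are smooth on the compact set above, and $\mathfrak h_{a,0}=|\cdot|_0^2$. This proves 1.

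Choose a basis of $V_q$ that is orthonormal at $a$. In the chart $\Phi_a$, its Gram matrix is the identity at $0$ and has uniformly bounded first and second derivatives. This proves 2.

The affine map $\Phi_{tz}^{-1}\Phi_z$ has linear part $\Gamma_{tz}^{-1}\Gamma_z$, of norm at most $1$. Its constant term has length $(1-t)|z|/\rho(tz)\le1$. Composition with such maps is uniformly bounded on $E_q$, which proves 3.

For 4, put $u=\Phi_\zeta^{-1}(z)$. Since $\rho(z)>0$, (3) gives $|u|<|1-\langle u,\zeta\rangle|=\lambda$. Also $\lambda\ge\frac12$. The polynomial $v\circ\Phi_\zeta$ has degree at most $m$ and coefficients $O(|v|_\zeta)$, while $\|\Gamma_\zeta^{-1}\|\le\rho(\zeta)^{-1}$. Therefore
$$|v(z)|\le C\lambda^m|v|_\zeta,\qquad |Nv(z)|\le C\rho(\zeta)^{-1}\lambda^{m-1}|v|_\zeta.\qquad∎$$

**Corollary 7.** *For every $R>0$ there are $R'\in(0,R)$ and $C$ such that the following holds for all $a\in\mathbb B$ and $0\le q\le n$. Let $y:D(a,R)\to V_{q-1}$ be holomorphic. Assume $\varepsilon y=0$ if $q\ge1$, and assume that every germ of $y$ lies in $\mathcal O_zM$ if $q=0$. Then some holomorphic $G:D(a,R')\to V_q$ satisfies*
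$$\varepsilon G=y,\qquad \sup_{D(a,R')}|G(z)|_z\le C\sup_{D(a,R)}|y(z)|_z.$$

*Proof.* Consider $u\mapsto\Phi_a^*\bigl(y(\Phi_au)\bigr)$ on the ball of radius $\min(\frac14,R/\kappa)$. By (2), Lemma 3 and (F2), it is the image under $\varepsilon$ of a holomorphic function with values in $V_q(\Phi_a^*\widetilde M)$. Since $\Phi_a^*\widetilde M\in\mathfrak X$, Proposition 5 applies with constants independent of $a$. Transfer its conclusion back using (2), (G1) and Lemma 6(1). ∎

## 5. Changing the weight in the $\bar\partial$-equation

Fix $\alpha>-1$ and put $c=n+1+\alpha$, so that $c>n$. For a $V_q$-valued $(0,k)$-form $\omega$, let $|\omega|(z)$ be its norm with respect to $g$ and the jet metric. Put
$$\|\omega\|_\beta^2=\int_{\mathbb B}|\omega|^2\rho^\beta\,dV.$$

Wedging with $dz_1\wedge\dots\wedge dz_n$ identifies this, up to a constant factor, with the $L^2$ norm on $(n,k)$-forms for the bundle metric $|\cdot|_z^2\rho^\beta$. By Lemma 6(2), the curvature operator of this metric is at least $\beta k-C$. We may therefore fix an integer $\ell\ge1$ such that (F3) applies at $\beta=\alpha+2\ell$, for all $k\ge1$ and $0\le q\le n$.

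To return to the weight $\alpha$, observe that the Toeplitz operator $T_\rho$ on $A^2_\alpha$ equals $(\alpha+1)(N+c)^{-1}$. We extend $N+c$ and its inverse to forms. With $\delta_t(z)=tz$, put
$$\mathcal R\omega=\frac{d}{dt}\Big|_{t=1}t^c\delta_t^*\omega,\qquad J\omega=\int_0^1t^{c-1}\delta_t^*\omega\,dt.$$
The operator $\mathcal R$ acts on the coefficients of a $(0,k)$-form as $X+k+c$, and it commutes with $\bar\partial$. Derivatives are taken in the sense of distributions.

On Euclidean $L^2(\mathbb B_R)$, $R<1$, the pullback $\delta_t^*$ has norm at most $t^{-n}$. Since $c>n$, the integral defining $J$ converges in $L^2_{\rm loc}$. Moreover, $\bar\partial J\omega=J\bar\partial\omega$ whenever $\omega,\bar\partial\omega\in L^2_{\rm loc}$. Integrating $\frac d{dt}(t^c\delta_t^*\omega)$ over $(0,1)$ gives $\mathcal RJ\omega=\omega$ for $\omega\in L^2_{\rm loc}$. It also gives $J\mathcal R\omega=\omega$ if, in addition, $\mathcal R\omega\in L^2_{\rm loc}$.

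**Lemma 8.** *For $\beta>-1$, we have $\|J\omega\|_\beta\le C_\beta\|\omega\|_{\beta+2}$.*

*Proof.* In $g$-orthonormal frames, the differential of $\delta_t$ is the contraction $t\Gamma_{tz}^{-1}\Gamma_z$. Together with Lemma 6(3), this gives
$$|J\omega|(x\xi)\le Cx^{-c}\int_0^xy^{c-1}|\omega|(y\xi)\,dy\qquad(|\xi|=1,\ 0<x<1).$$
The region $x\le\frac12$ is covered by the local $L^2$ bound above.

For $x>\frac12$, split the integral at $y=\frac12$. The first part is controlled by Cauchy–Schwarz against $y^{2n-1}dy$, using $c>n$ and the integrability of $(1-x)^\beta$. The second is controlled by Hardy's inequality
$$\int_{1/2}^1\Big(\int_{1/2}^xh\Big)^2(1-x)^\beta dx\le\frac4{(\beta+1)^2}\int_{1/2}^1h(x)^2(1-x)^{\beta+2}dx.$$
Integrate over $\xi$. ∎

Define
$$\|\omega\|_*=\sum_{j=0}^\ell\|\mathcal R^j\omega\|_{\alpha+2j}.$$

**Proposition 9.** *Let $\omega$ be a $V_q$-valued $(0,k)$-form with $\|\omega\|_*<\infty$, where $0\le q\le n$.*

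1. *We have $\|\varepsilon\omega\|_*\le C\|\omega\|_*$.*
2. *If $k\ge1$ and $\bar\partial\omega=0$, then $\omega=\bar\partial u$ for a $V_q$-valued form $u$ with $\|u\|_*\le C\|\omega\|_*$.*

*Proof.* By (2), $\varepsilon$ is the same polynomial matrix in every chart, once $\Phi_a^*$ is applied to the values. So (G3) shows that $(X^i\varepsilon)(a)$ has operator norm at most $C_i\rho(a)^{-i}$ in the jet metrics. Part 1 follows from the Leibniz rule
$$\mathcal R^j(\varepsilon\omega)=\sum_i\binom ji(X^i\varepsilon)\mathcal R^{j-i}\omega.$$

For part 2, use (F3) to solve $\bar\partial v=\mathcal R^\ell\omega$ with $\|v\|_{\alpha+2\ell}\le C\|\omega\|_*$. Put $u=J^\ell v$. Then $\bar\partial u=J^\ell\mathcal R^\ell\omega=\omega$, and $\mathcal R^ju=J^{\ell-j}v$ for $j\le\ell$. Apply Lemma 8 repeatedly. ∎

## 6. The projection as an inverse Toeplitz operator

Let $\mathcal A$ be the Hilbert space of holomorphic maps $F:\mathbb B\to V_0$ with
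$$\|F\|_\alpha^2=\int|F(z)|_z^2\rho^\alpha\,dV<\infty.$$
Write $F(\zeta;z)$ for the value at $z$ of the polynomial $F(\zeta)$, so that $(\varepsilon F)(z)=F(z;z)$.

Let $\mathcal M$ be the set of $f\in(A^2_\alpha)^r$ whose germ at each $z\in\mathbb B$ lies in $\mathcal O_zM$. Then $\varepsilon:\mathcal A\to\mathcal M$ is a contraction.

**Theorem 10 (division).** *Every $f\in\mathcal M$ equals $\varepsilon F$ for some $F\in\mathcal A$ with $\|F\|_*\le C\|f\|_\alpha$. Moreover, $\mathcal M=[M]$.*

*Proof.* **Step 1: local lifts.** Put $R_{-1}=1$. For $q=0,\dots,n$, let $R_q$ be the radius $R'$ given by Corollary 7 for $R=R_{q-1}/2$. Choose a partition of unity as in (G2), with $\eta\le R_n/4$.

Call a tuple $I=(i_0,\dots,i_q)$ *admissible* if the balls $D(a_{i_\nu},\eta)$ have a common point. Put $F_\emptyset=f$. For admissible $I$ with $q\le n$, we construct holomorphic maps $F_I:D(a_{i_0},R_q)\to V_q$ such that
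$$\varepsilon F_I=\sum_{\nu=0}^q(-1)^\nu F_{i_0\dots\widehat{i_\nu}\dots i_q},\qquad \sup|F_I(z)|_z\le C\max_\nu\sup_{D(a_{i_\nu},1)}|f|. \tag{4}$$

Proceed by induction on $q$. The centres in an admissible tuple are within $2\eta$ of one another, so the alternating sum is defined on $D(a_{i_0},R_{q-1}/2)$. For $q=0$ it equals $f$. For $q\ge1$ it is annihilated by $\varepsilon$, because the terms given by the preceding instance of (4) cancel in pairs. Corollary 7 therefore supplies $F_I$.

**Step 2: patching.** For $0\le q\le n$, define the $V_q$-valued $(0,q)$-form
$$\omega_q=\sum_IF_I\,\chi_{i_0}\,\bar\partial\chi_{i_1}\wedge\dots\wedge\bar\partial\chi_{i_q}.$$
Since $\sum\chi_i=1$ and $\sum\bar\partial\chi_i=0$, (4) gives
$$\varepsilon\omega_0=f,\qquad \varepsilon\omega_q=\bar\partial\omega_{q-1}\quad(1\le q\le n). \tag{5}$$

At any point $z$, only boundedly many tuples contribute. Each corresponding $F_I$ is holomorphic on $D(z,R_n/2)$, with jet norm at most $Cf^\#(z)$ there. Cauchy's estimates in the chart $\Phi_z$, together with (G1)–(G3) and Lemma 6(1), give
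$$|\mathcal R^j\omega_q|(z)\le C\rho(z)^{-j}f^\#(z)\qquad(0\le j\le\ell).$$
By (F4), $\|\omega_q\|_*\le C\|f\|_\alpha$.

**Step 3: correction.** Put $u_{n+1}=0$. For $q=n,\dots,1$, use Proposition 9 to find a $V_q$-valued $(0,q-1)$-form $u_q$ with
$$\bar\partial u_q=\omega_q-\varepsilon u_{q+1},\qquad\|u_q\|_*\le C\|f\|_\alpha.$$
This requires the right side to be $\bar\partial$-closed. For $q=n$ it is closed for degree reasons. For $0\le q<n$, (5) gives
$$\bar\partial(\omega_q-\varepsilon u_{q+1})=\varepsilon\omega_{q+1}-\varepsilon(\omega_{q+1}-\varepsilon u_{q+2})=0.$$
The case $q=0$ shows that $F=\omega_0-\varepsilon u_1$ is holomorphic. It satisfies $\varepsilon F=f$ and $\|F\|_*\le C\|f\|_\alpha$.

**Step 4: density.** Bounded lifting and completeness of $\mathcal A$ show that $\mathcal M=\varepsilon\mathcal A$ is closed. Hence $[M]\subset\mathcal M$.

Conversely, let $f$ and $F$ be as above, and put $G=\mathcal RF$ and $\beta=\alpha+2>0$. Then $\|G\|_\beta<\infty$. Lemma 6(3) and the inequality $\rho(z)\le\rho(tz)$ give
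$$\int_{|z|>x}|G(tz)|_z^2\rho^\beta dV\le Ct^{-2n}\int_{|z|>tx}|G(z)|_z^2\rho^\beta dV.$$
The right side is small when $t$ and $x$ are near $1$. Together with locally uniform convergence, this shows that $\|G\circ\delta_t-G\|_\beta\to0$ as $t\to1$.

Since $J$ commutes with dilations, Lemma 8 gives $F\circ\delta_t\to F$ in $\mathcal A$. Each $\varepsilon(F\circ\delta_t)$ is a finite combination of elements of $M$ with coefficients holomorphic on $\mathbb B_{1/t}$, so it lies in $[M]$. Therefore $f\in[M]$. ∎

Consider the matrix weight $w(z)=\varepsilon_0(z)^*\varepsilon_0(z)$ on $V_0$, where the adjoint is taken in the jet metric. Its Toeplitz operator on $\mathcal A$ is $T_w=\varepsilon^*\varepsilon$. By Theorem 10, the map $\varepsilon:\mathcal A\to(A^2_\alpha)^r$ has closed range $[M]$. Thus $T_w$ has a bounded inverse on $(\ker T_w)^\perp$, and
$$P=\varepsilon\,T_w^{-1}\varepsilon^*. \tag{6}$$
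This is the analogue, for submodules, of Engliš's identity.

## 7. Proof of (1) in case (b)

Let $f\in[M]$ and put $F=T_w^{-1}\varepsilon^*f$. By (6), $f(z)=F(z;z)$ and $\|F\|_\alpha\le C\|f\|_\alpha$. Everything constructed below depends linearly on $f$.

Put $b=\alpha+m$, and define
$$K(z,\zeta)=\frac{c_b\,\rho(\zeta)^b}{(1-\langle z,\zeta\rangle)^{n+1+b}},\qquad U_jf(z)=\int K(z,\zeta)\bar\zeta_jf(\zeta)\,dV(\zeta).$$
Evaluation on monomials gives $Z_j^*=(N+c)^{-1}\partial_j$ and $U_j=(N+c+m)^{-1}\partial_j$. Hence
$$Z_j^*-U_j=m(N+c+m)^{-1}Z_j^*. \tag{7}$$

Choose a basis $\{v_i\}$ of $V_0\subset M$, and write $F(\zeta)=\sum F^i(\zeta)v_i$. By Lemma 6(4), $|F^i(\zeta)|\le C\rho(\zeta)^{-m}|F(\zeta)|_\zeta$. Thus $F^i\in L^1(\rho^b dV)$, and we may define
$$h(z)=\int K(z,\zeta)\bar\zeta_jF(\zeta;z)\,dV(\zeta)=\sum_i(U_jF^i)(z)\,v_i(z).$$
Every germ of $h$ lies in $\mathcal O_zM$.

Put $\phi=U_jf-h$ and $\Delta(\zeta,z)=F(\zeta;\zeta)-F(\zeta;z)$. Then
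$$\phi(z)=\int\bar\zeta_jK(z,\zeta)\Delta(\zeta,z)\,dV(\zeta).$$
The reproducing formula, applied to $f$ and to the $F^i$, gives
$$\int K(z,\zeta)\Delta(\zeta,z)\,dV(\zeta)=f(z)-F(z;z)=0.$$
Apply $N+1$ to both identities, and subtract $\bar z_j$ times the second from the first. This yields
$$(N+1)\phi(z)=\int(\bar\zeta_j-\bar z_j)\,(N_z+1)\bigl[K(z,\zeta)\Delta(\zeta,z)\bigr]\,dV(\zeta).$$

We have $|z-\zeta|^2\le2|1-\langle z,\zeta\rangle|$ and $|N_zK|\le C|K|/|1-\langle z,\zeta\rangle|$. Using Lemma 6(4) and $b-m=\alpha$, we obtain
$$|(N+1)\phi(z)|\le C\int\frac{\rho(\zeta)^\alpha\,|F(\zeta)|_\zeta}{|1-\langle z,\zeta\rangle|^{n+\alpha+3/2}}\,dV(\zeta).$$
By (F4), $\|(N+1)\phi\|_{\alpha+1}\le C\|f\|_\alpha$.

On homogeneous polynomials of degree $k$, we have $\|\cdot\|_{\alpha+1}^2=\frac{\alpha+1}{k+c}\|\cdot\|_\alpha^2$. Therefore
$$\|(N+1)^{1/2}\phi\|_\alpha\le C\|f\|_\alpha. \tag{8}$$
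In particular, $h=U_jf-\phi$ lies in $(A^2_\alpha)^r$. So $h\in\mathcal M=[M]$, and $Qh=0$.

Define
$$B_jf=(N+1)^{1/2}\bigl(\phi+(Z_j^*-U_j)f\bigr)\quad\text{for }f\in[M],$$
and $B_j=0$ on $[M]^\perp$. By (7) and (8), $B_j$ is bounded. Since $Z_j^*f=h+(N+1)^{-1/2}B_jf$, identity (1) follows. ∎

## 8. Proof of (1) in case (a)

Let $G_l\subset\mathcal P^r$ be the span of the monomials of weighted degree $l$, and let $\lambda_j$ be the weighted degree of $z_j$. Put $G_l=0$ for $l<0$. In every regular space, the $G_l$ are mutually orthogonal and are preserved by $P$, $Q$ and $N$. Moreover, $Z_j^*G_l\subset G_{l-\lambda_j}$.

The ordinary degrees $k$ occurring in $G_l$ satisfy $k+1\asymp l+1$. Apply (1) in $A_0^2$ and project onto $G_{l-\lambda_j}$. This gives
$$\operatorname{dist}\bigl(Z_j^*f,\ M\cap G_{l-\lambda_j}\bigr)\le C(l+1)^{-1/2}\|f\|\qquad(f\in M\cap G_l), \tag{9}$$
with the norm and adjoint of $A^2_0$.

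On polynomials of ordinary degree $k\geq1$ that are homogeneous, the adjoint of $Z_j$ in $H$ is $b_k/b_{k-1}$ times its adjoint in $A^2_0$. So the two adjoints differ on $G_l$ by an operator of norm $O(1/(l+1))$.

Also, $|\log(b_k/b_{k-1})|\le C/k$ implies that $b_k\asymp b_l$ whenever $k+1\asymp l+1$. Hence $\|\cdot\|_H^2\asymp b_l\|\cdot\|_0^2$ on both $G_l$ and $G_{l-\lambda_j}$.

It follows that (9) holds with the norm and adjoint of $H$. By orthogonality of the $G_l$, the operator $B_j=(N+1)^{1/2}QZ_j^*P$ is bounded on $H^r$. This proves (1). ∎

## 9. The Schatten estimates

Put $Y=Q(N+1)^{-1/2}$, and let $\Pi_k$ be the orthogonal projection onto $\mathcal P^r_{\le k}$. The range of $Y\Pi_k$ lies in $Q\mathcal P^r_{\le k}$, and $Q$ annihilates $M_{\le k}$. By (F1),
$$\operatorname{rank}(Y\Pi_k)\le C(k+1)^d,\qquad \|Y(1-\Pi_k)\|\le(k+2)^{-1/2}.$$
Thus $Y\in\mathcal S^{2d,\infty}$ when $d\ge1$. When $d=0$, the quotient $\mathcal P^r/M$ is finite-dimensional, so $Q$ has finite rank.

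Since $[M]$ is invariant under $Z_j$, identity (1) gives
$$[P,Z_j]=PZ_jQ=B_j^*Y^*.$$
This proves the first inclusion of Theorem 1.

In $A^2_0$, direct calculation gives
$$[Z_i^*,Z_j]=(N+n+1)^{-1}(\delta_{ij}-Z_jZ_i^*).$$
By the comparison of adjoints in §8, in every regular space $[Z_i^*,Z_j]$ preserves degree and has norm $O(1/(k+1))$ in degree $k$. Hence
$$[Z_i^*,Z_j]=(N+1)^{-1/2}C_{ij}(N+1)^{-1/2}$$
with $C_{ij}$ bounded. In particular, $[Z_i^*,Z_j]\in\mathcal S^{n,\infty}$.

Finally, invariance of $[M]$ and (1) give
$$[(Z_i^Q)^*,Z_j^Q]=Q[Z_i^*,Z_j]Q-QZ_i^*PZ_jQ=Y(C_{ij}-B_iB_j^*)Y^*$$
and
$$[(Z_i^P)^*,Z_j^P]=P[Z_i^*,Z_j]P+PZ_jQZ_i^*P=P[Z_i^*,Z_j]P+B_j^*Y^*YB_i.$$
A product of two operators in $\mathcal S^{2d,\infty}$ lies in $\mathcal S^{d,\infty}$, and $d\le n$. This proves the remaining inclusions. The description of $[M]$ in case (b) is part of Theorem 10, so Theorem 1 is proved. ∎
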